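# Euclidean Matching in Dynamic Streams and the Pyramid Transform Modulo Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cost of a minimum-weight perfect matching of a point set in $[\Delta]^d$, for fixed $d$, given as a stream of insertions and deletions. We construct a linear sketch of $2^{(\epsilon^{-1}\log\log\Delta)^{O(1)}}$ bits from which this cost can be estimated within a factor of $1\pm\epsilon$. The earlier algorithm, due to Indyk (2004), has approximation factor $O(\log\Delta)$. To our knowledge, no constant factor was known in space $\Delta^{o(1)}$, even in the plane.

The sketch resembles the approach of Indyk and Price to sparse recovery under Earth-Mover Distance: it recovers a thin subtree of the pyramid transform and decodes it non-linearly. The analysis uses the traveling salesman theorem of Jones and Okikiolu.

## 1 Introduction

A *dynamic geometric stream* describes a multiset $X$ of points in $[\Delta]^d$ by insertions and deletions. The usual way to process it is to maintain a *linear sketch* $Ax$, where $x$ is the vector of multiplicities and $A$ is a random matrix with few rows.

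Indyk [Ind04] introduced this model with five problems: minimum spanning tree, $k$-median, facility location, bichromatic matching and minimum-weight matching. The first three now have $(1+\epsilon)$-approximations in the plane [FIS08, FS05, CLMS13]. Planar bichromatic matching, or Earth-Mover Distance (EMD), has an $O(1/\gamma)$-approximation in space $\Delta^\gamma$ [ABIW09]. See [CJKV20, PSW26] for recent accounts of the area.

This paper concerns the fifth problem. Here $|X|$ is even, any two points may be paired, and the goal is to estimate
$$\operatorname{cost}(X)=\min_{\text{perfect matchings }F}\ \sum_{pq\in F}\|p-q\|_2 .$$
We know of no published improvement on the $O(\log\Delta)$ factor of [Ind04].

**Results.** The cost depends only on $x \bmod 2$, so we work over $\mathbb F_2$.

**Theorem 1.1.** *Fix $d\ge2$. For $0<\epsilon<1/2$ and $\Delta\ge16$ there is a distribution over $m\times\Delta^d$ matrices $A$ over $\mathbb F_2$, with*
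$$m=2^{(\epsilon^{-1}\log\log\Delta)^{O(1)}},$$
*such that for every $X$ of even size, $\operatorname{cost}(X)$ can be estimated from $Ax$ within a factor of $1\pm\epsilon$ with probability $2/3$. Storing the random seed, updating the sketch and decoding it take $m^{O(1)}$ bits.*

| Source | Space in bits, for fixed $\epsilon$ | Approximation |
|---|---|---|
| [Ind04] | $(\log\Delta)^{O(1)}$ | $O(\log\Delta)$ |
| Theorem 1.1 | $(\log\Delta)^{(\log\log\Delta)^{O(1)}}$ | $1+\epsilon$ |

The space is quasi-polynomial in $\log\Delta$. We do not obtain polylogarithmic space, and we make no claim about decoding time.

**Connections.** Matching cost is the analogue of the EMD norm with coefficients in $\mathbb F_2$. Since the sketch is linear, two parties can sketch their sets separately and then estimate the cost of matching up the symmetric difference.

Offline, the problem has the approximation scheme of Arora [Aro98], whose dynamic program reads the whole input. Sampling this program is difficult because distant scales interact. A long edge can be replaced by an alternating path along a chain of very short edges. Such a chain may be hidden among many other short edges that are of no use.

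**Techniques.** The *pyramid transform* [Cha02, IT03] lists the mass in each cell of a family of nested grids, weighted by the side of the cell. Taking its norm loses a factor of $\log\Delta$. Indyk and Price [IP11] avoided this loss for sparse recovery. They showed that the coordinates that matter form a rooted tree of small width, recovered that tree from a sketch, and decoded it non-linearly.

We also recover a tree, in the pyramid of parities. Our tree is random, and contains each cell with probability roughly proportional to its weight. It lets us simulate a few *rounds* of a computation in which cells look at the surroundings of their ancestors and estimate sums over their descendants (Section 3).

We start from the $O(\log\Delta)$-approximate solution given by the pyramid and improve it repeatedly. One improvement has three parts.

1. We fit a line to the current solution in every cube. The alternating cycles that lead to the optimum must follow these lines at nearly all scales (Section 4). This plays the role of model alignment in [IP11].
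2. Where the relevant points are nearly collinear, there is no choice to make. The remaining choices, called *moves*, have small total size (Section 5).
3. The moves can then be split into groups of small nesting depth, and each group is optimized in few rounds (Section 6).

Several ingredients are borrowed.

- Cutting out dense cells and patching follow [Kar77, Aro98, BGK12]. The splitting into groups is Baker's technique [Bak94].
- The graph in Section 5 is a net spanner [GGN06], used in the spirit of [RS98]. Its stopping rule is modeled on corona decompositions [DS91].
- Lemma 3.2 is the second moment calculation for percolation on trees [Lyo92].
- Lemma 4.1 is a discrete form of the curve surgery in [HS24]. Lemma 4.2 is related to the square function estimate of [Tol15].
- Nested sampling of dynamic programs appears in [SS10, AKO10].

## 2 Preliminaries

**Notation and assumptions.** All constants, including those in exponents, depend only on $d$. We write $|pq|$ for Euclidean distance, $B(p,r)$ for a closed ball, and $\ell(I)$ for the side of a cube $I$.

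We assume that $\epsilon$ is sufficiently small and $\Delta$ sufficiently large, and we prove an error bound of $O(\epsilon)$. We also assume $\epsilon\ge1/\log\Delta$, since otherwise we can store $x$. Let $M$ be the power of two in $[1/\epsilon,2/\epsilon)$, and let $c=2+\sqrt d$. Thus $M\ge6c$.

**Chains.** A *chain* $F$ is a finite set of segments, and $w(F)$ is their total length. Chains and point sets are added modulo two. The boundary $\partial F$ is the set of points of odd degree. By the triangle inequality,
$$\operatorname{cost}(X)=\min\{w(F):\partial F=X\}.$$
From now on $X$ is the set of points of odd multiplicity, and $\mathrm{OPT}=\operatorname{cost}(X)$.

**Pyramid.** Let $l_0=1-\log M$ and $l=\lceil(d+3)\log\Delta\rceil$. Take nested grids of half-open *cells*, of side $2^j$ at *level* $j$, for $l_0\le j\le l$. Translate them all by one uniform vector from $\{\frac12,\frac32,\dots,2^l-\frac12\}^d$. There are $L=O(\log\Delta)$ levels.

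A cell of level at least $0$ is *odd* if it contains an odd number of points of $X$. These parities are linear in $x$. The weight of the pyramid is
$$W=\sum_{q\text{ odd}}\ell(q).$$

Put $\mu=\epsilon^{-1}\log L$. We call a quantity *small* if it is at most $\mu^{O(1)}$, and *moderate* if it is at most $2^{\mu^{O(1)}}$.

**Tools.** The first tool is standard: use a BCH syndrome and verify the answer with a fingerprint.

**Fact 2.1.** *For vectors of dimension $\Delta^{O(1)}$, there is an $\mathbb F_2$-linear sketch of $(s\log\Delta)^{O(1)}$ bits that returns the vector if it is $s$-sparse, and otherwise reports that it is not. The error probability can be made $\Delta^{-C}$ for any constant $C$.*

Applied to subsamples at geometric rates, it also approximates Hamming weight within a factor of two. So a sketch of polylogarithmic size gives $\hat W\in[W,2W]$ with high probability. If $\hat W=0$ we output $0$.

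**Theorem 2.2** ([Jon90, Oki92]). *Let $\Gamma\subset\mathbb R^d$ be a curve of length $|\Gamma|$. For a cube $I$ with concentric triple $3I$, put*
$$\beta(I)=\min_{\text{lines }g}\ \sup_{p\in\Gamma\cap3I}\operatorname{dist}(p,g)/\ell(I).$$
*Then $\sum_I\beta(I)^2\ell(I)=O(|\Gamma|)$, where $I$ runs over the dyadic cubes.*

## 3 Framework for matching estimation

We first split the input into pieces of bounded density. We then describe the computations on a piece that a sketch can simulate, and reduce the theorem to three properties of one such computation.

### 3.1 Pieces

A segment $f$ between distinct lattice points has two *atoms*, one at each endpoint. Each has *weight* $\lambda=|f|$. Each is *born* at level $b(f)$, the least $j$ with $|f|\le M2^{j-1}$. Note that $b(f)\ge l_0$ and $2^{b(f)}<4|f|/M$.

A chain is *$D$-bounded* if, in every cell of every level $j$, the atoms born at levels at most $j$ have total weight at most $D2^j$.

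Let $H=\lceil(L/\epsilon)^{d+2}\rceil$. For each $j\ge0$, we *$j$-mark* every cell $q'$ of level between $0$ and $j$ with probability $\ell(q')/2^j$, using $O(L)$-wise independence. For a cell $q$ of level $j$, let $n(q)$ be the number of $j$-marked odd cells inside $q$. Call $q$ *heavy* if $n(q)>H$.

The *label* of $q$ consists of its parity and the sketch of Fact 2.1, with $s=H$, of the set of these $n(q)$ cells. Labels are linear in $x$. With high probability, every label reveals whether its cell is heavy.

Let $\rho$ be the least power of two that is at least $200d\hat W$. The *roots* are the cells of side $\rho$ that meet $[\Delta]^d$, together with the children of the heavy cells of side at most $\rho$. The *piece* of a root $R$ is the tree obtained by descending from $R$, stopping at heavy cells and at level $0$.

Let $o(q)$ be the lexicographically first lattice point of $q$. Define
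$$F_R=\sum_{\substack{q\ne R\text{ odd,}\\ q\text{ in the piece of }R}} o(q)\,o(\text{parent of }q),\qquad \mathrm{OPT}_R=\operatorname{cost}(\partial F_R).$$
Segments of length zero are always omitted. The next lemma is proved in Appendix A.

**Lemma 3.1.** *With probability at least $0.9$, all of the following hold.*

1. *$W\le\rho=O(L\cdot\mathrm{OPT})$.*
2. *The cells with non-zero labels have total side $O(LW)$.*
3. *Every $F_R$ is $O(HM)$-bounded, and $\sum_Rw(F_R)\le\sqrt d\,W$.*
4. *$\sum_R\mathrm{OPT}_R=(1\pm O(\epsilon))\mathrm{OPT}$.*

### 3.2 Rounds

Fix a cell $R$ of level $J$. Each subcell of $R$, down to level $l_0$, has a state. Initially this is its label, which is empty at negative levels. Let $\Lambda$ be a sufficiently large moderate number.

The *view* of $q$ is the set of cells $q'\subseteq R$ with
$$\ell(q')\ge\ell(q)/\Lambda\quad\text{and}\quad\operatorname{dist}(q,q')\le\Lambda\max\{\ell(q),\ell(q')\}.$$

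A *trial* gives a fair bit to each pair consisting of a cell $R$ and a subcell of it. The bits are pairwise independent within each level of the subcell, and independent across levels. A cell $q'\subseteq q$ *survives from $q$* if every cell on the path from $q'$ up to $q$, other than $q$, has bit $1$. This has probability $\ell(q')/\ell(q)$.

In a *round* we draw $\Lambda$ fresh independent trials. Each cell $q$ then computes its new state from shared randomness, the states in its view, and the states of the cells that survive from $q$ in some trial.

**Lemma 3.2.** *Let numbers $y_{q'}$, for $q'\subseteq q$, be fixed before a trial. Put $y(r)=\sum_{q'\subseteq r}|y_{q'}|$, and suppose that $y(r)\le U\ell(r)$ for every cell $r\subseteq q$. Let $Y$ be the sum of $y_{q'}\ell(q)/\ell(q')$ over the cells that survive from $q$. Then*
$$\mathbb EY=\sum y_{q'},\qquad \mathbb EY^2\le LU\ell(q)\,y(q).$$

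*Proof.* The first claim is immediate. Two cells $q',q''$ with lowest common ancestor $r$ both survive with probability $\ell(q')\ell(q'')/(\ell(r)\ell(q))$. Hence
$$\mathbb EY^2\le\ell(q)\sum_r\frac{y(r)^2}{\ell(r)}\le U\ell(q)\sum_ry(r)\le LU\ell(q)y(q).\qquad\square$$

This gives two operations.

*Estimates.* A median of means over $O(LU^2\gamma^{-2}\log(1/p))$ trials estimates the sum within $\gamma\ell(q)$, with failure probability $p$. Below, $U$, $1/\gamma$ and the logarithm of the total number of sums are always moderate. So, with probability $0.99$, all estimates in all pieces are within their tolerances. We then call the run *accurate*. A sum over a cube of side $h2^j$, with $h$ small and the terms held at levels at most $j$, takes one more round: add the estimates of the level-$j$ cells that meet the cube.

*Picks.* Suppose the terms are weights of atoms and the estimate is at least $2\zeta\ell(q)$. Then the mean over all trials is at least $\zeta\ell(q)$. The cell can pick an atom with probability proportional to its contribution to this mean. The unconditional probability of picking a given atom of weight $\lambda$ is $O(\lambda/(\zeta\ell(q)))$. We use only this marginal bound, so all cells can share one random number.

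**Lemma 3.3.** *After $T$ rounds, the state of $R$ depends only on the randomness and on the labels in a tree $\mathcal T_R$ rooted at $R$. This tree does not depend on $x$, and*
$$\Pr[q\in\mathcal T_R]\le(L\Lambda)^{O(T)}\,\ell(q)/\ell(R).$$

*Proof.* Work backwards from the set $\{R\}$. For each round, add the views of the current cells and the cells that survive from them. The set remains closed under taking ancestors within $R$.

Suppose every $q$ is currently present with probability at most $p\,\ell(q)/\ell(R)$. If $q'$ lies in the view of a present cell, then by closure it lies in the view of a present cell of side between $\ell(q')$ and $\Lambda\ell(q')$. There are $\Lambda^{O(1)}$ candidates, so this has probability at most $\Lambda^{O(1)}p\,\ell(q')/\ell(R)$.

The trials of this round are independent of the current set. So $q'$ survives from a present ancestor with probability at most $L\Lambda p\,\ell(q')/\ell(R)$. $\square$

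### 3.3 Improvement steps

The cells *hold* a chain if each atom, with its segment, is known to the cell that contains it at its birth level.

An *improvement step* starts with the cells holding a $D$-bounded chain $F$, where $D$ is moderate and the endpoints are lattice points of $R$. It ends with the cells holding a chain $F'$, also on lattice points of $R$, with $\partial F'=\partial F$. We require three properties.

- **A. (Progress.)** $\mathbb E\big[(w(F')-\operatorname{cost}(\partial F))\cdot\mathbf 1_{\text{accurate}}\big]=O(\epsilon)\,w(F)$.
- **B. (Density.)** In an accurate run, $F'$ is $M^{O(1)}LD$-bounded.
- **C. (Locality.)** The number of rounds is small.

**Lemma 3.4.** *An improvement step with Properties A, B and C implies Theorem 1.1.*

*Proof.* Condition on Lemma 3.1. In each piece, the cells compute $F_R$ from their views and apply the step $k=\lceil\log(L/\epsilon)\rceil$ times. Call the result $F_R^*$.

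By Property B, all chains in an accurate run are $D$-bounded with $\log D=O(\log^2(L/\epsilon))$. By Property C, the total number $T$ of rounds is small. Iterating Property A gives
$$\mathbb E\big[(w(F_R^*)-\mathrm{OPT}_R)\mathbf 1_{\text{accurate}}\big]\le O(\epsilon)\mathrm{OPT}_R+2^{-k}w(F_R).$$
The differences on the left are non-negative. By Lemma 3.1 and Markov's inequality, with probability $0.98$ the run is accurate and
$$\sum_Rw(F_R^*)=(1\pm O(\epsilon))\mathrm{OPT}.$$

In a last round, $R$ averages the estimator of Lemma 3.2 over $\Lambda$ trials to get an unbiased estimate $Y_R$ of $w(F^*_R)$. *Select* each cell $R$ with $1\le\ell(R)\le\rho$ with probability $p_R=\min\{1,\Lambda\ell(R)/\rho\}$, pairwise independently. Output
$$\sum_{\text{selected roots }R}Y_R/p_R .$$
Given the earlier rounds, the terms are uncorrelated and the expectation is $\sum_Rw(F_R^*)$. By Lemma 3.2, the term of $R$ has variance at most $LD\rho\,w(F_R^*)/\Lambda$, whether or not $p_R=1$. Since $\rho=O(L\cdot\mathrm{OPT})$, Chebyshev's inequality gives error $O(\epsilon)\mathrm{OPT}$ with probability $0.99$.

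The output depends only on the labels in the trees $\mathcal T_R$ of the selected cells, and on the labels of the parents of those cells. By Lemma 3.3, a cell $q$ is needed with probability at most $(L\Lambda)^{O(T)}\ell(q)/\rho$. By parts 1 and 2 of Lemma 3.1, the expected number of needed non-zero labels is moderate.

For each of the at most $L$ possible values of $\rho$, the set of needed cells does not depend on $x$. We sketch the vector of their labels using Fact 2.1. For the correct $\rho$, this vector is recovered with probability $0.99$. The total failure probability is less than $1/3$.

All seeds have moderate length. To decode, recompute each value whenever it is needed, running through the cells it depends on one at a time. The recursion has moderate depth and each call keeps a moderate number of bits. Membership in $\mathcal T_R$ is decided in the same way during updates. Sums need only be evaluated to their tolerances. The exact comparisons in Section 5 involve $(ML)^{O(1)}$ square roots of integers, and can be made in space $(ML)^{O(1)}$ [Can88]. $\square$

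The next three sections construct the step. Fix $R$ and $F$. Levels now range from $l_0$ to $J$, and $x,y$ denote atoms or their locations.

## 4 Alignment with fitted lines

### 4.1 Regular loops

A closed polygon is a *regular loop* if, for every ball of radius $r$, its vertices in the ball are covered by two subpaths of length at most $2r/\epsilon$ each.

**Lemma 4.1.** *There is a family of regular loops that uses every segment of $F$ exactly once, and whose other edges have total length at most $\operatorname{cost}(\partial F)+O(\epsilon)w(F)$.*

*Proof.* The multigraph formed by $F$ and an optimal matching of $\partial F$ has even degrees. Split it into closed polygons. Their total length is at most $2w(F)$.

In a polygon, take a non-empty subpath $\gamma$ with the fewest edges whose ends satisfy $|uv|\le\epsilon|\gamma|$. The whole polygon qualifies, and a single edge does not. Output $\gamma$ closed by the edge $vu$. Replace $\gamma$ by $uv$ in the polygon, and repeat until nothing is left.

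Each step shortens the polygon by at least $(1-\epsilon)|\gamma|$ and creates edges of total length at most $2\epsilon|\gamma|$. So the new edges have total length $O(\epsilon)w(F)$.

By minimality, every proper subpath of $\gamma$ has length at most $1/\epsilon$ times the distance between its ends. So the vertices of $\gamma$ in a ball of radius $r$, apart from the last vertex of $\gamma$, lie on one subpath of length at most $2r/\epsilon$. $\square$

The loops appear only in the analysis. For a loop $\Gamma$, let $J_\Gamma$ be the least $j$ with $\operatorname{diam}\Gamma\le\sqrt d\,2^j$. Then $l_0\le J_\Gamma\le J$ and $2^{J_\Gamma}=O(|\Gamma|)$.

### 4.2 Lines

We use the standard one-third trick. The *cubes of level $j$* are
$$64M2^j\big([0,1)^d+z+(-1)^js\big),\qquad z\in\mathbb Z^d,\quad s\in\{0,\tfrac13,\tfrac23\}^d.$$
For fixed $s$ they form a nested system, which over our finite range of levels is a translate of the dyadic one. At every level, each point lies in the middle third of some cube.

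The *core* of $I$ is the set of points at distance at least $\ell(I)/6$ from the complement of $I$. A curve that meets the core either stays in $I$ or has length at least $\ell(I)/6$ inside it. So disjoint cubes whose cores meet a curve $\gamma$ satisfy
$$\sum\ell(I)\le6|\gamma|+\max\ell(I).\tag{1}$$

An atom is *counted* in a cube $I$ of level $j$ if it lies in $I$ and is born at a level at most $j$. Let $m(I)$ be the weight of the counted atoms.

For every cube that meets $R$, we compute a line $g_I$ that meets $I$ and minimizes
$$\sum_{y\text{ counted in }I}\lambda(y)\operatorname{dist}(y,g)^2/\ell(I)^2$$
over all lines $g$, up to an additive $\epsilon2^j/L$. An exact minimizer passes through the centroid, so only lines that meet $I$ need be considered. For these, the objective is a bounded combination of the normalized moments of order at most two. Thus $O(1)$ rounds suffice.

The lines are fitted to all of $F$, most of which may have nothing to do with a given loop. They still approximate that loop.

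**Lemma 4.2.** *Let $\Gamma$ be a regular loop. Let $\mathcal I$ be the set of cubes $I$, of levels $j\le J_\Gamma$, that have a vertex of $\Gamma$ in their core and satisfy $m(I)\ge\epsilon2^j$. Put $\alpha(I)=\sup_{p\in\Gamma\cap I}\operatorname{dist}(p,g_I)/\ell(I)$. In an accurate run,*
$$\sum_{I\in\mathcal I}\alpha(I)^2\ell(I)\le M^{O(1)}\log(MD)\,|\Gamma|.$$

*Proof.* Divide $\mathcal I$ into $O(\log(MD))$ classes, according to the shift $s$ and the power of two $\tau$ with $\tau\le m(I)/\ell(I)<2\tau$. Fix a class. All cubes in this proof belong to it.

For an atom $y$ that is counted in some cube, let $I_y$ be the smallest such cube. Each of these atoms is also counted in a maximal cube. By (1), their total weight is $O(\tau M|\Gamma|)$. Define
$$\sigma(I)^2=\frac1{m(I)}\sum_{y\text{ counted in }I}\lambda(y)\frac{\ell(I_y)^2}{\ell(I)^2}.$$
Summing a geometric series for each $y$ gives $\sum_I\sigma(I)^2\ell(I)=O(M|\Gamma|)$.

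Put $e(I)^2=\beta(I)^2+\sigma(I)^2+1/L$. At each level, the cubes have total side $O(M|\Gamma|)$ by (1). Together with Theorem 2.2, this gives
$$\sum_Ie(I)^2\ell(I)=O(M|\Gamma|).$$
It remains to show that $\alpha(I)=O(e(I)/\epsilon)$.

Write $\ell=\ell(I)$ and $e=e(I)$. Let $\kappa$ be a sufficiently small constant multiple of $\epsilon$. Since $\alpha(I)\le\sqrt d$, we may assume that $e/\kappa$ is below a small constant.

*The weight is close to two lines.* Let $g^*$ attain $\beta(I)$. A counted atom $y$ is within $\sqrt d\,\ell(I_y)$ of a vertex of $\Gamma$ in $I_y\subseteq I$. So the weighted mean of $\operatorname{dist}(y,g^*)^2$ is $O(e^2\ell^2)$. By the choice of $g_I$, the same holds for $g_I$. Hence atoms of total weight at least $m(I)/2$ are within $O(e\ell)$ of both lines.

*The weight is spread out.* Consider a ball of radius $\kappa\ell$. The counted atoms with $\ell(I_y)>\kappa\ell$ weigh at most $m(I)\sigma(I)^2/\kappa^2\le m(I)/8$.

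Every other counted atom in the ball is counted in a cube of side at most $\kappa\ell$ that meets the ball. The maximal such cubes are disjoint. Their cores contain vertices of $\Gamma$ that lie in one ball of radius $O(\kappa\ell)$. By regularity and (1), their total side is $O(\kappa\ell/\epsilon)$. So these atoms weigh $O(\tau\kappa\ell/\epsilon)\le m(I)/8$.

Thus no ball of radius $\kappa\ell$ carries more than $m(I)/4$. There are therefore two atoms at distance at least $\kappa\ell$ from each other, both within $O(e\ell)$ of both lines. By linear extrapolation, every point of $g^*$ within $O(\ell)$ of $I$ is within $O(e\ell/\kappa)$ of $g_I$. Since $\Gamma\cap I$ is within $e\ell$ of $g^*$, we get $\alpha(I)=O(e/\kappa)$. $\square$

### 4.3 Nets

For a point $x$, put
$$\operatorname{dev}_j(x)=\sum_{I}\operatorname{dist}(x,g_I)^2/\ell(I)^2,$$
where $I$ runs over the cubes of level $j$ with $x$ in their core. This is always $O(1)$.

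An atom $x$ is *alive at level $j$* if
$$b(x)\le j\quad\text{and}\quad\sum_{i=b(x)}^j\operatorname{dev}_i(x)\le K.$$
Here $K=M^{O(1)}\log(MD)$ is fixed in Lemma 4.3. It is small. An atom can determine from its view the levels at which it is alive.

Let $\zeta=\epsilon/(4\cdot3^d)$. Each cell of level $j$ estimates, within $\zeta2^j$, the weight of its atoms that are alive at level $j$. If the estimate is at least $2\zeta2^j$, it picks one of them.

We build nested sets $N_J\subseteq\dots\subseteq N_{l_0}$ from the top down. To obtain $N_j$, start from $N_{j+1}$, with $N_{J+1}=\emptyset$. Add each pick of level $j$ that is at distance at least $2^j$ from all points already present.

We process the cells in $2^d$ phases, according to the parities of their coordinates. Picks in the same phase do not conflict. Thus $N_j$ is $2^j$-separated, and membership in it depends only on the picks of levels $i\ge j$ within distance $O(2^i)$.

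Let $a_j(x)$ be the point of $N_j$ nearest to $x$, with ties broken lexicographically. An atom $x$ on a loop $\Gamma$ is *good* if $\operatorname{dist}(x,N_j)\le c2^j$ for all $b(x)\le j\le J_\Gamma$.

**Lemma 4.3.** *In an accurate run, the atoms that are not good have total weight $O(\epsilon)w(F)$.*

*Proof.* Fix a loop $\Gamma$ and a set $S$ of its atoms. Call $x\in S$ *thin in $S$* if, for some $j\in[b(x),J_\Gamma]$, the atoms of $S\cap B(x,2^j)$ born at levels at most $j$ weigh less than $\epsilon2^j$.

The thin atoms weigh $O(\epsilon|\Gamma|)$. To see this, fix a witnessing $j$ for each of them. In decreasing order of $j$, greedily choose disjoint balls $B(x,2^{j-1})$. Their radii sum to $O(|\Gamma|)$. Every thin atom lies in the double of a chosen ball whose level is at least its own birth level, and the claim follows.

Let $S_0$ be the set of all atoms of $\Gamma$. Obtain $S_1$ by deleting those thin in $S_0$. If $x\in S_1$, then every cube of level in $[b(x),J_\Gamma]$ with $x$ in its core belongs to $\mathcal I$. By regularity, the atoms of $\Gamma$ counted in a cube $I$ weigh $O(\ell(I)/\epsilon)$. So Lemma 4.2 gives
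$$\sum_{x\in S_1}\lambda(x)\sum_{j=b(x)}^{J_\Gamma}\operatorname{dev}_j(x)\le M^{O(1)}\log(MD)|\Gamma|.$$
Choose $K$ so that the right side is at most $\epsilon K|\Gamma|$.

Let $S_2\subseteq S_1$ consist of the atoms alive at level $J_\Gamma$. By Markov's inequality, this loses weight at most $\epsilon|\Gamma|$. Obtain $S_3$ by deleting the atoms thin in $S_2$.

Let $x\in S_3$ and $b(x)\le j\le J_\Gamma$. One of the at most $3^d$ cells of level $j$ that meet $B(x,2^j)$ has alive weight at least $4\zeta2^j$, so it makes a pick. The pick is within $(1+\sqrt d)2^j$ of $x$ and within $2^j$ of $N_j$. Hence $x$ is good.

Finally, sum over the loops, whose total length is $O(w(F))$. $\square$

For $v\in N_j$, let $\varphi_j(v)$ be the least number such that $N_j\cap B(v,10M2^j)$ lies within $\varphi_j(v)2^j$ of a line. Put
$$\Psi=\sum_j\sum_{v\in N_j}\varphi_j(v)^22^j.$$

**Lemma 4.4.** $\mathbb E\Psi\le M^{O(1)}K\,w(F)$.

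*Proof.* If $v$ is in the middle third of a cube of level $j$, then $B(v,10M2^j)$ lies in its core. Use the line of that cube. Since $N_j$ is separated, we get
$$\Psi\le M^{O(1)}\sum_j\sum_{v\in N_j}2^j\operatorname{dev}_j(v).$$

Fix an atom $x$. The levels $j<b(x)$ contribute $O(2^{b(x)})=O(\lambda(x))$ to the double sum.

For $j\ge b(x)$, the atom enters $N_j$ only if it is picked at some level $i\ge j$. This requires it to be alive at level $j$, and has probability $O(\lambda(x)/(\zeta2^j))$. These levels therefore contribute $O(K\lambda(x)/\zeta)$ in expectation. $\square$

## 5 A sparse set of moves

Let $E$ be the set of segments $uv$ such that $u,v\in N_j$ and $0<|uv|\le M2^j$ for some $j$. Along a straight stretch, $E$ contains many equivalent routes. We first send them all to one canonical route.

### 5.1 Canonical walks

Put $\theta=1/(4M)$.

**Lemma 5.1.** *Let $S\subseteq N_j$ lie within $\varphi2^j$ of a line, where $4\varphi^2<\theta$. Order $S$ by projection to the line. Let $u<v$ be points of $S$ with $|uv|\le2M2^j$.*

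1. *A monotone path in $S$ from $u$ to $v$ has length at most $(1+4\varphi^2)|uv|$.*
2. *Any other path in $S$ from $u$ to $v$ has length more than $(1+\theta)|uv|$.*
3. *If $u\le u'<v'\le v$, then $|u'v'|\le|uv|$.*

*Proof.* By Pythagoras and separation, each distance in $S$ is at most $1+4\varphi^2$ times its projection. This gives part 1.

A backward step has projection at least $2^{j-1}$. So a path that contains one has length at least $(1-4\varphi^2)|uv|+2^j$. Since $2^j\ge2\theta|uv|$, part 2 follows.

For part 3, the monotone path $u,u',v',v$ has length at most $|uv|+2^{j-1}$. Unless $u'v'=uv$, it contains another edge of length at least $2^j$. $\square$

The *level* $j(e)$ of an edge $e\in E$ is the least $j\ge l_0$ with $|e|\le2M2^j$. Both ends of $e$ lie in $N_{j(e)}$.

A *detour* for $e$ is a simple path in $E$ between its ends that has at least two edges, has all its vertices in $N_{j(e)}$, and has length at most $(1+\theta)|e|$. By separation, each edge $e'$ of a detour satisfies
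$$|e|/(2M)\le|e'|\le(1-\theta)|e|.\tag{2}$$
If $e$ has detours, fix one that lies in $N_i$ for the largest possible $i$, with ties broken lexicographically. Write its length as $(1+\operatorname{ex}(e))|e|$.

Process the edges that have detours in decreasing order of length, declaring each *split* or *frozen* as follows. Among the split edges whose fixed detour contains $e$, the *parent* of $e$ is one with the largest debt. Put
$$\operatorname{debt}(e)=\operatorname{ex}(e)+\operatorname{debt}(\text{parent of }e),$$
where the second term is zero if there is no parent. The edge is split if $\operatorname{debt}(e)\le\theta$, and frozen otherwise.

Let $G$ be the set of edges of $E$ that are not split. The walk $\pi(e)$ in $G$ is obtained from $e$ by repeatedly replacing split edges with their fixed detours. Define $\pi_j(e)$ in the same way, but replace only edges of length at least $2^j$. We also regard $\pi$ and $\pi_j$ as linear maps on chains. Then $\pi=\pi\circ\pi_j$.

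**Lemma 5.2.** *The walk $\pi(e)$ has length at most $\exp(\theta)|e|$. The frozen edges have total length at most $M^{O(1)}\Psi$.*

*Proof.* For split edges we show by induction on length that
$$|\pi(e)|\le\exp(\theta-\operatorname{debt}(e)+\operatorname{ex}(e))\,|e|.$$
Each edge $e'$ of the detour satisfies $|\pi(e')|\le\exp(\theta-\operatorname{debt}(e))|e'|$. This is clear if $e'\in G$. Otherwise it follows from the induction hypothesis and $\operatorname{debt}(e')-\operatorname{ex}(e')\ge\operatorname{debt}(e)$. Summing over $e'$ completes the induction.

Next, let $v$ be an end of $e$. Then $\operatorname{ex}(e)\le4\varphi_{j(e)}(v)^2$. This is trivial if the right side is at least $\theta$, and otherwise follows from Lemma 5.1. Hence
$$\sum_e\operatorname{ex}(e)|e|\le M^{O(1)}\Psi .$$

The debt of a frozen edge exceeds $\theta$. It equals the sum of $\operatorname{ex}$ over the edge and its ancestors. The frozen edges that equal $e$ or descend from $e$ are distinct edges of the walk $\pi(e)$, so their total length is at most $2|e|$. Therefore
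$$\theta\sum_{f\text{ frozen}}|f|\le2\sum_e\operatorname{ex}(e)|e|.\qquad\square$$

### 5.2 Moves

A *quadrilateral of level $j$* is a closed walk $v_0v_1v_2v_3v_0$ in $E$, with repeated vertices allowed, such that:

- its vertices lie in $N_j$ and have pairwise distances at most $2M2^j$;
- its first three sides have length at most $M2^j$.

There are two kinds of *moves*. Each move $z$ has a level $j(z)$, a *net part* $\nu(z)\subseteq E$, and a price.

1. Every quadrilateral $z$ of level $j$ with $\pi_j(z)\ne0$ is a move. Its net part is $z$ and its price is zero.
2. Let $f=xy\in F$ and $j=b(f)$, and suppose both ends are within $c2^j$ of $N_j$. Then the *flip* of $f$ is a move of level $j$. Its net part is $a_j(x)a_j(y)$, and its *legs* are $xa_j(x)$ and $ya_j(y)$. Its price is the length of the legs minus $|f|$.

Performing a move adds $\pi(\nu(z))$ to the chain. A flip also adds $f$ and its legs. The boundary does not change. After a set $S$ of moves is performed, the chain has length at most
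$$\Phi(S)=w(F)+\sum_{z\in S}\operatorname{price}(z)+w\Big(\sum_{z\in S}\pi(\nu(z))\Big).$$

**Lemma 5.3.** *Let $\Omega=\sum_z2^{j(z)}$, summed over all moves. Then $\Omega\le w(F)+M^{O(1)}\Psi$. In particular, $\mathbb E\Omega\le K'w(F)$ for a small $K'$.*

*Proof.* The flips contribute at most $w(F)$.

Let $z$ be a quadrilateral of level $j$, and let $S=N_j\cap B(v_0,10M2^j)$. Suppose that $4\varphi_j(v_0)^2<\theta$ and that no frozen edge has both ends in $S$. We claim that $\pi_j(z)=0$.

List the points of $S$ from the first vertex of $z$ to the last, in the order of Lemma 5.1, as $u_0<\dots<u_n$. By part 3 of that lemma, their pairwise distances are at most $2M2^j$. Each consecutive pair is spanned by one of the three short sides of $z$, so it is an edge of $E$.

We show by induction on $r-p$ that every edge $u_pu_r\in E$ satisfies
$$\pi_j(u_pu_r)=\sum_{p\le i<r}\pi_j(u_iu_{i+1}).$$
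If $r-p\ge2$, the path through consecutive points is a detour in $N_j$. So the fixed detour also lies in $N_j$. Its length keeps it inside $S$, and so it is monotone. The edge is not frozen and has length at least $2^j$. Hence $\pi_j$ replaces it with this detour, and the induction hypothesis applies.

A closed walk spans each consecutive pair an even number of times. This proves the claim.

Each $v_0$ starts $M^{O(1)}$ quadrilaterals of level $j$. Those with $4\varphi_j(v_0)^2\ge\theta$ therefore contribute $M^{O(1)}\Psi$. A frozen edge $f$ affects $M^{O(1)}$ quadrilaterals at each level with $2^j\le|f|$, and none at other levels. Now apply Lemmas 5.2 and 4.4. $\square$

**Lemma 5.4.** *In an accurate run, $\min_S\Phi(S)\le\operatorname{cost}(\partial F)+O(\epsilon)w(F)$.*

*Proof.* Flip every segment of $F$ whose two atoms are good. By Lemma 4.3, the other segments have total length $O(\epsilon)w(F)$. The legs also have total length $O(\epsilon)w(F)$.

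On each loop $\Gamma$, join consecutive flipped segments by straight *links*. By Lemma 4.1, the links have total length at most $\operatorname{cost}(\partial F)+O(\epsilon)w(F)$.

For a link between atoms $x$ and $y$, let $j\ge\max\{b(x),b(y)\}$ be least with $|xy|\le M2^{j-1}$. Then $j\le J_\Gamma$. Replace the link by the *route*
$$a_{b(x)}(x),\dots,a_j(x),\ a_j(y),\dots,a_{b(y)}(y).$$
This is a walk in $E$ of length at most
$$|xy|+O(2^j)=|xy|+O(\epsilon)\big(|xy|+\lambda(x)+\lambda(y)\big).$$

The routes and the net parts of the flips on $\Gamma$ form a closed walk. Its vertices are *anchors*, meaning points $a_i(x)$ with $x$ good on $\Gamma$ and $b(x)\le i\le J_\Gamma$. We claim that every chain in $E$ with zero boundary, all of whose vertices are anchors, is a sum of quadrilaterals.

Suppose the vertices lie in $N_j$, where $j<J_\Gamma$. If $v\in N_{j+1}$, put $v'=v$. Otherwise write $v=a_i(x)$, where necessarily $i\le j$, and put $v'=a_{j+1}(x)$. In both cases $|vv'|\le3c2^j$.

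An edge $uv$ with an end outside $N_{j+1}$ has length at most $M2^j$. Since $M\ge6c$, the walk $u'uvv'u'$ is a quadrilateral of level $j$. Add all these quadrilaterals to the chain. Each non-zero edge $vv'$ is added once for each edge at $v$, which is an even number of times. The result has zero boundary, and its vertices are anchors in $N_{j+1}$.

At level $j=J_\Gamma$, all anchors are within $(\sqrt d+2c)2^j\le M2^j$ of each other. The remaining chain is then a sum of triangles, which are degenerate quadrilaterals. This proves the claim.

Let $S$ consist of the flips, together with the quadrilateral moves that are used an odd number of times over all loops. Quadrilaterals that are not moves vanish under $\pi$. So $\sum_{z\in S}\pi(\nu(z))$ is the image under $\pi$ of the sum of the routes. Lemma 5.2 bounds its length, and the result follows. $\square$

### 5.3 Locality and density

The fixed detour of $e$ is determined by the nets $N_i$, $i\ge j(e)$, within distance $2|e|$. The status of $e$ depends only on the edges $e'$ from which $e$ can be reached by repeatedly passing to a detour edge. By (2), each such $e'$ is longer than $e$ and lies within $O(M|e'|)$ of it. The same edges determine how often $e$ occurs in any walk $\pi(e')$.

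So once the picks are made, a cell can compute from its view the nearby edges and moves of its own level and of all higher levels. It can also decide, for each edge $f\in G$ of its level with an end in it, which moves have $f\in\pi(\nu(z))$.

**Lemma 5.5.** *Consider an accurate run and a cell $q$ of level $j$. The sum of $2^i$, over the edges of $E$ and the moves that have level $i\le j$ and a vertex in $q$, is at most $M^{O(1)}LD2^j$. Performing any set of moves gives an $M^{O(1)}LD$-bounded chain.*

*Proof.* The cell contains $O(1)$ points of $N_j$. A cell of level $i$ makes a pick only if its alive weight is at least $\zeta2^i$. So $q$ contains at most $D2^{j-i}/\zeta$ picks of level $i$. It follows that
$$\sum_{i\le j}2^i|N_i\cap q|=O(LD/\zeta)\,2^j.$$
Each point of $N_i$ lies in $M^{O(1)}$ edges and quadrilaterals of level $i$. A flip of $f$ has $2^{b(f)}\le|f|$, so the flips are controlled by $D$-boundedness. This proves the first claim.

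The new chain consists of segments of $F$, edges of $G$, and legs. In bounding the weight in $q$, the first claim and the boundedness of $F$ cover everything except legs of flips of level above $j$.

Such a leg counts only if its length is at most $M2^{j-1}$. The flipped segment then has an atom within that distance of $q$. By $D$-boundedness there are at most $M^{O(1)}D$ such atoms of each birth level above $j$. These legs therefore also contribute at most $M^{O(1)}LD2^j$. $\square$

## 6 Choosing the moves

### 6.1 Groups of small depth

Let $h$ be the least power of two that is at least $M^2K'/\epsilon$. Take a fresh randomly shifted system of nested *boxes*, of side $h2^j$ at level $j$.

For a move $z$ of level $j$, the walk $\pi(\nu(z))$ lies in the ball of radius $10M2^j$ around its first vertex. If this ball lies in one box of level $j$, assign $z$ to that box $Q(z)$. Otherwise discard $z$.

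A move is discarded with probability $O(M/h)$. Removing it from a set changes $\Phi$ by $O(M2^j)$. So the expected increase in $\min\Phi$ is
$$O(M^2/h)\,\mathbb E\Omega=O(\epsilon)w(F).\tag{3}$$

Assign each edge $f\in G$ to the box $Q(f)$ of level $j(f)$ that contains its lexicographically first end. If $f\in\pi(\nu(z))$ for a remaining move $z$, then $|f|\le2M2^{j(z)}$. Hence $Q(f)\subseteq Q(z)$.

A box is *active* if a move is assigned to it. The active boxes form a forest under inclusion. For a parameter $t$, choose a uniform residue modulo $t$, and *cut* every active box whose depth in the forest has this residue. Detach each cut box from its parent. The resulting trees are the *groups*. Each has at most $t$ boxes on any path from its root.

The *owner* of $f\in G$ is the smallest active box containing $Q(f)$. An edge without an owner is never used. Define $\tilde\Phi$ like $\Phi$, except that the coefficient of $f$ is computed only from the moves in the group of its owner.

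**Lemma 6.1.** *For a suitable small $t$, we have $\mathbb E\max_S|\Phi(S)-\tilde\Phi(S)|\le\epsilon w(F)$, where $S$ ranges over sets of remaining moves.*

*Proof.* The coefficient of $f$ can differ only if $f\in\pi(\nu(z))$ and $Q(f)\subseteq Q\subsetneq Q(z)$ for some cut box $Q$. Let $i$ be the level of $Q$.

The edges of $\nu(z)$ have length at least $2^i$, while $|f|\le2M2^i$. Follow the sequence of replacements from $\nu(z)$ to $f$, and stop at the first edge $e$ of length at most $2M2^i$. By (2), $|e|\ge2^i$. Also, $e$ lies within $O(M2^i)$ of $Q$.

The ends of such edges form a $2^i/M$-separated set. So there are $(hM)^{O(1)}$ possibilities for $e$, and each has $|\pi(e)|=O(M2^i)$. The edges $f$ affected by $Q$ thus have total length at most $(hM)^{O(1)}2^i$.

An active box is cut with probability $1/t$. The expected total is therefore at most $(hM)^{O(1)}\mathbb E\Omega/t$. Take $t=(hM)^{O(1)}K'/\epsilon$. $\square$

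### 6.2 Optimizing a group

**Lemma 6.2.** *In $O(t)$ rounds the cells can choose a set $S$ and hold the resulting chain. In an accurate run,*
$$\tilde\Phi(S)\le\min\tilde\Phi+2\epsilon\Omega/K'.$$

*Proof.* Each active box $Q$ is managed by a cell of the same level that meets it. Let $\sigma$ specify the chosen moves at the proper ancestors of $Q$ in its group. The least contribution to $\tilde\Phi$ of $Q$ and its descendants in the group is
$$V(Q,\sigma)=\min_{S_Q}\Big[\operatorname{price}(S_Q)+\sum_{f\text{ owned by }Q}|f|\,\chi_f(\sigma,S_Q)+\sum_{Q'}V\big(Q',(\sigma,S_Q)\big)\Big].$$
Here $S_Q$ is a set of moves assigned to $Q$. The number $\chi_f\in\{0,1\}$ is the resulting coefficient of $f$, and $Q'$ runs over the children of $Q$ in its group.

Evaluate this recursion in $t$ stages, from the deepest position in each group to the top, in all groups at once. At each stage, use the values $\hat V$ already computed for the children. Estimate the bracket within $(\epsilon/K')2^j$, where $j$ is the level of $Q$, for every pair $(\sigma,S_Q)$.

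We check the conditions of Section 3.2.

- By Section 5.3, the cell holding an edge or a child box can determine its term. The terms are fixed before the fresh trials are drawn.
- The children $Q'$ are disjoint. Each $|\hat V(Q',\cdot)|$ is at most the sum of the edge lengths, absolute prices and tolerances at or below $Q'$. So by Lemma 5.5, the hypothesis of Lemma 3.2 holds with a moderate $U$.
- By Lemma 5.5, a box has a moderate number of moves. So $(\sigma,S_Q)$ is described by a moderate number of bits.

Now choose the sets $S_Q$ from the top down, each time minimizing the estimated bracket.

Let $\operatorname{err}(Q)$ be the sum of the tolerances at $Q$ and its descendants in the group. By induction, $\hat V(Q,\sigma)\le V(Q,\sigma)+\operatorname{err}(Q)$. Likewise, the true contribution of our choices is at most $\hat V(Q,\sigma)+\operatorname{err}(Q)$. All the tolerances sum to at most $\epsilon\Omega/K'$, which gives the stated bound.

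The choice at $Q$ depends only on $Q$ and its ancestors, whose managers are in view. So all choices are made in one round. In one more round, each cell determines its atoms of the new chain, by Section 5.3. $\square$

### 6.3 Application to matching

*Proof of Theorem 1.1.* The improvement step fits the lines, makes the picks, and performs the set of moves chosen in Lemma 6.2.

The first two operations take $O(1)$ rounds and the last takes $O(t)$. This is Property C. Property B is Lemma 5.5.

For Property A, we have $w(F')\le\Phi(S)$. In an accurate run, $\Phi(S)$ exceeds the minimum in Lemma 5.4 by at most the sum of three non-negative terms:

- the loss from discarded moves;
- $2\max_S|\Phi(S)-\tilde\Phi(S)|$;
- $2\epsilon\Omega/K'$.

By (3), Lemma 6.1 and Lemma 5.3, each has expectation $O(\epsilon)w(F)$. The theorem now follows from Lemma 3.4, after rescaling $\epsilon$. $\square$

## Appendix A: Splitting into pieces

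*Proof of Lemma 3.1.* Fix an optimal matching $F^*$ of $X$. For $j\ge0$, let $\chi_j$ count the crossings of its segments with the grid hyperplanes of level $j$. Then $\mathbb E\chi_j\le\sqrt d\,\mathrm{OPT}/2^j$.

Let $\rho_0$ be the least power of two that is at least $100\sqrt d\,\mathrm{OPT}$. With probability at least $0.98$, no segment crosses the grid of side $\rho_0$, and
$$\sum_j2^j\chi_j=O(L\cdot\mathrm{OPT}).\tag{4}$$
Assume these events.

*Part 1.* Some segment leaves each odd cell, so $W\le2\sum_j2^j\chi_j$. All cells of side at least $\rho_0$ are even. Joining $o(q)$ to $o(\text{parent of }q)$ for every odd $q$ therefore gives a chain with boundary $X$. Hence $\mathrm{OPT}\le\sqrt d\,W$. This proves part 1, and also shows that $\rho\ge\rho_0$.

*Part 2.* Let $W(q)$ be the total side of the odd cells inside $q$. Then $\mathbb En(q)=W(q)/\ell(q)$. So with probability $0.99$,
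$$\sum_q\ell(q)n(q)\le100LW.$$
An odd cell is always marked at its own level. So a non-zero label has $n(q)\ge1$, and part 2 follows. The same bound gives
$$\sum_{q\text{ heavy}}\ell(q)=O(L^2\,\mathrm{OPT}/H).\tag{5}$$

*Part 3.* A sum of $k$-wise independent indicators whose mean is at least a large constant times $k$ falls below half its mean with probability $2^{-\Omega(k)}$ [SSS95]. So with probability $0.99$, every cell that is not heavy has $W(q)\le2H\ell(q)$.

A non-zero segment contributed by an odd cell $q'$ has length between $\ell(q')$ and $\sqrt d\,\ell(q')$, and lies in the parent of $q'$. This gives the bound on the total length.

The atoms of $F_R$ in a cell of level $j$ that are born at levels at most $j$ come from odd cells properly inside its ancestor of side $\min\{M2^j,\ell(R)\}$. If there are any, that ancestor is an internal node of the piece, and so it is not heavy. The atoms therefore weigh $O(HM2^j)$.

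*Part 4.* Let $\Theta_R$ be $R$ with the heavy leaves of its piece removed. The parity of a cell is the sum of the parities of its children, so
$$\partial F_R=(X\cap\Theta_R)+[R\text{ odd}]\,o(R)+\sum_{q\text{ odd heavy leaf}}o(q).$$
Take optimal chains for all the pieces, and join each odd child of a heavy cell to that cell. The result has boundary $X$. By (5),
$$\mathrm{OPT}\le\sum_R\mathrm{OPT}_R+O(\epsilon)\mathrm{OPT}.$$

Conversely, restrict the segments of $F^*$ to $\Theta_R$. For a cell $q$, let $C_q$ be the multiset of points at which segments of $F^*$ enter or leave $q$. Its size has the parity of $q$. The boundary of the restricted chain differs from $\partial F_R$ by the sum of the even multisets $C_q+[q\text{ odd}]\,o(q)$. Here $q$ is $R$ or a heavy leaf of its piece. For a root of side $\rho$, this multiset is empty.

To match such a multiset, split $q$ into subcubes of side at most $\epsilon\ell(q)/L$. Pair points within subcubes as far as possible, and pair the rest arbitrarily. The cost is
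$$O\big(\epsilon|C_q|/L+(L/\epsilon)^d\big)\,\ell(q).$$
Each cell is treated at most twice, and each treated cell is heavy or a child of a heavy cell. The regions $\Theta_R$ are disjoint. At level $j$ we have $\sum_q|C_q|\le2\chi_j$. So (4) and (5) give
$$\sum_R\mathrm{OPT}_R\le\mathrm{OPT}+O(\epsilon)\mathrm{OPT}+O\big((L/\epsilon)^dL^2/H\big)\mathrm{OPT}=(1+O(\epsilon))\mathrm{OPT}.\qquad\square$$
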